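\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\kk}{\mathbf k}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\A}{\mathbf A}
\newcommand{\ca}{\mathcal A}
\newcommand{\ci}{\mathcal I}
\newcommand{\cj}{\mathcal J}
\newcommand{\co}{\mathcal O}
\newcommand{\cu}{\mathcal U}
\newcommand{\cy}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Contracting slices and embedded resolution of Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
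We show that in every characteristic a Schubert variety has an equivariant embedded resolution which changes nothing outside its singular locus. The same holds for closed Deligne--Lusztig varieties, for orbit closures of Dynkin quivers and, in very good characteristic, for nilpotent orbit closures.
\end{abstract}
\maketitle

\section*{Introduction}

In the early 1970s, Hansen \cite{Ha} and Demazure \cite{De} resolved the singularities of Schubert varieties by means of the Bott--Samelson varieties. These resolutions exist in every characteristic, but they usually modify part of the smooth locus. In characteristic $0$, Hironaka's theorem \cite{Hi} gives much more. The flag variety can be modified over the singular locus of a Schubert variety $V$ alone, so that the strict transform of $V$ is smooth and has normal crossings with the exceptional divisor. Whether this can be done in positive characteristic is the problem of embedded resolution for Schubert varieties. The closest results that we know concern special cases. Vainsencher \cite{Va} treated rank loci of matrices, Cibotaru \cite{Ci} constructed embedded resolutions for Schubert varieties in Grassmannians, and Da Silva \cite{Da} studied when a resolution of Bott--Samelson type is an isomorphism over the smooth locus.

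In this paper, we solve the problem for all unions of Schubert varieties, in all partial flag varieties and in every characteristic (Corollary \ref{schubert}). We deduce this from a general theorem on group actions with contracting slices (Theorem \ref{main}), which also applies to several other families of orbit closures. The method is to blow up the orbits one at a time, with the weights of the contracting cocharacters. After each step, the only singularities left are those along the orbits not yet blown up, together with finite diagonalizable stabilizers. A theorem of Bergh \cite{Be} then removes the stabilizers.

Inverse images in our final statements carry the reduced structure. We do not claim that the ideal of $V$ becomes invertible.

\section{Some filtrations}

\subsection{} Let $\kk$ be an algebraically closed field of any characteristic. All schemes are of finite type over $\kk$, and a variety is a reduced separated scheme. For a morphism $f$ and an ideal sheaf $\ci$ on its target, $f^*\ci$ denotes the inverse image ideal.

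Let $E$ be a simple normal crossings divisor in a smooth variety $Y$. We say that a closed subvariety $V$ of $Y$ has \emph{normal crossings with} $E$ if at each point of $V$ there is a regular system of parameters such that $V$, and each component of $E$ through the point, is defined by some of the parameters. In particular, $V$ is then smooth.

\subsection{}\label{slice} Let $H$ be a smooth affine algebraic group acting on a variety $X$. For $x \in X$, let $H_x$ be its reduced stabilizer. A \emph{contracting slice} at $x$ consists of a cocharacter $\lambda: \Gm \to H_x$ and a $\lambda$-stable locally closed affine subvariety $S$ of $X$ containing $x$, such that

(a) $\lim_{t \to 0} \lambda(t) s=x$ for all $s \in S$;

(b) the action map $a: H \times S \to X$ is smooth, and $x$ is the only point of $S \cap Hx$;

(c) $\lim_{t \to 0} \lambda(t)^{-1} h \lambda(t)$ exists in $H$ for all $h \in H_x$.

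Slices with properties (a) and (b) are a standard tool, see \cite{KL}, \cite{Sl} and \cite{MS}. We add (c) to make the weights invariant under $H$.

Let $\kk[S]_n$ be the space of functions $f$ with $f(\lambda(t) s)=t^n f(s)$. By (a), $\kk[S]_n=0$ for $n<0$ and $\kk[S]_0=\kk$. So $(t,s) \mapsto \lambda(t)s$ extends to a morphism $\A^1 \times S \to S$ with $\lambda(0)s=x$. For $n \in \mathbb Z$, set $$\fm_n=\bigoplus_{j \ge n} \kk[S]_j.$$

\begin{lem}\label{descent}
Let $(\lambda, S)$ be a contracting slice at $x$ and $U$ be an $H$-stable open subset of $X$ which contains $Hx$ as a closed subset. Then $S \subset U$. For each $n$, there is a unique ideal sheaf $\ci_n$ on $U$ which is the unit ideal outside $Hx$ and such that $a^*\ci_n$ is generated by $\fm_n$. It is $H$-stable.
\end{lem}

\begin{proof}
By \ref{slice} (a), $S \subset U$. Consider the fibre product $$R=\{(h,s,s') \in H \times S \times S;\ hs=s'\}$$ and its projections $p(h,s,s')=s$ and $p'(h,s,s')=s'$. The map $p'$ is a base change of $a$, hence smooth. The involution $(h,s,s') \mapsto (h^{-1},s',s)$ interchanges $p$ and $p'$, so $p$ is smooth too. Thus the fibre $p^{-1}(x)$ is reduced, and by \ref{slice} (b) it is $H_x$. Let $\Gm$ act on $R$ by $$t \cdot (h,s,s')=(\lambda(t) h \lambda(t)^{-1}, \lambda(t)s, \lambda(t)s').$$ Both projections are equivariant. Since $p$ is flat, we have equivariant isomorphisms $$p^*\fm_j/p^*\fm_{j+1} \cong \co_{H_x} \otimes \kk[S]_j.$$

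Let $f \in \kk[S]_n$. Suppose that $f \circ p'$ is not a section of $p^*\fm_n$. Let $j<n$ be the largest integer such that it is a section of $p^*\fm_j$. Its image in $\kk[H_x] \otimes \kk[S]_j$ is nonzero and has weight $n$. So there is a nonzero $c \in \kk[H_x]$ with $$c(\lambda(t)^{-1} h \lambda(t))=t^{j-n} c(h).$$ If $c(h) \neq 0$, the right side has no limit as $t \to 0$. Since $H_x$ is closed in $H$, this contradicts \ref{slice} (c).

Hence $p'^*\fm_n \subset p^*\fm_n$ for all $n$, and the involution gives equality. Now $(H \times S) \times_U (H \times S) \cong H \times R$, in such a way that the two maps to $S$ become $p$ and $p'$. By faithfully flat descent, the ideal generated by $\fm_n$ on $H \times S$ comes from a unique ideal on the open set $HS$. This is the unit ideal on $HS-Hx$, so it glues with the unit ideal on $U-Hx$. Uniqueness implies that it is $H$-stable.
\end{proof}

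\section{Weighted blow-ups}

\subsection{}\label{rees} By a \emph{filtration} on a scheme $Y$ we mean a decreasing sequence of ideal sheaves $\cj=(\cj_n)_{n \in \mathbb Z}$ such that $\cj_n=\co_Y$ for $n \le 0$, $\cj_n \cj_{n'} \subset \cj_{n+n'}$, and $\bigoplus_{n \ge 0} \cj_n$ is an $\co_Y$-algebra of finite type. These conditions can be checked on a smooth cover.

Let $\tau$ be a variable. We denote by $\Bl(Y,\cj)$ the open subscheme of $$\Spec_Y \bigoplus_{n \in \mathbb Z} \cj_n \tau^{-n}$$ obtained by removing the zero locus of $\bigoplus_{n>0} \cj_n \tau^{-n}$. The group $\Gm$ acts on it by scaling $\tau$. The quotient stack $[\Bl(Y,\cj)/\Gm]$ is the stack-theoretic Proj of $\bigoplus_{n \ge 0} \cj_n$, that is, the weighted blow-up of $Y$. Weighted blow-ups were used for resolution in characteristic $0$ in \cite{ATW}. The presentation by $\Bl(Y,\cj)$ is W{\l}odarczyk's cobordant blow-up \cite{Wl}, which he also applied to certain almost homogeneous singularities in positive characteristic.

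We will use the following properties.

(a) The formation of $\Bl(Y,\cj)$ commutes with flat base change on $Y$.

(b) Let $C$ be the zero locus of $\cj_1$. The locus $\tau \neq 0$ in $\Bl(Y,\cj)$ is $(Y-C) \times \Gm$, and the locus $\tau=0$ maps into $C$.

(c) For a contracting slice, $\Bl(S,\fm) \cong (S-\{x\}) \times \A^1$ and the map to $S$ is $(s,\tau) \mapsto \lambda(\tau)s$.

Parts (a) and (b) follow from the definition. For (c), send $f \in \kk[S]_n$ to $f\tau^{-n}$. This gives an isomorphism from $\kk[S][\tau]$ onto $\bigoplus_n \fm_n \tau^{-n}$.

\subsection{}\label{model} Let $X$ be an irreducible $H$-variety and $Z \neq X$ be a closed subset. We assume that $Z$ is a union of finitely many orbits $O_1, \ldots, O_m$ and that each of them contains a point with a contracting slice. We number the orbits so that their dimensions do not decrease, and set $$U_i=X-(O_1 \cup \cdots \cup O_i), \qquad T_i=\Gm^i.$$ Then $U_i$ is open in $X$ and $O_{i+1}$ is closed in $U_i$. The group $H \times T_i$ acts on $X \times \A^i$ factor by factor.

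An \emph{$i$-model} is an $H \times T_i$-variety $Y$ with an equivariant morphism $(\pi,t): Y \to X \times \A^i$, where $t=(t_1,\ldots,t_i)$, such that

(a) $(\pi,t)$ maps $Y^\circ=t^{-1}(\Gm^i)$ isomorphically onto $U_i \times \Gm^i$;

(b) there are a smooth surjective morphism $g: Y' \to Y$ and morphisms $\phi: Y' \to U_i$ and $\eta: g^{-1}(Y^\circ) \to H$ such that $$(\phi, tg): Y' \to U_i \times \A^i$$ is smooth and $\pi g=\eta \cdot \phi$ on $g^{-1}(Y^\circ)$.

Given an $i$-model $Y$ and an $H$-stable ideal sheaf $\ci$ on $U_i$, let $\ci^\sharp$ be the sheaf of functions on $Y$ whose restriction to $Y^\circ$ lies in $\pi^*\ci$. It is an $H \times T_i$-stable coherent ideal sheaf.

\begin{lem}\label{sharp}
With the notation of \ref{model} (b), we have $g^*\ci^\sharp=\phi^*\ci$.
\end{lem}

\begin{proof}
The two ideals agree on $g^{-1}(Y^\circ)$, because $\ci$ is $H$-stable and $\pi g=\eta \cdot \phi$ there. So it is enough to see that $t_1 \cdots t_i$ is not a zero divisor modulo either of them. For the first ideal, this follows from the definition of $\ci^\sharp$ and the flatness of $g$. For the second, it follows from the flatness of $(\phi, tg)$.
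\end{proof}

\begin{prop}\label{tower}
There are $i$-models $Y_i$ for $0 \le i \le m$ such that $Y_0=X$ and $Y_{i+1}=\Bl(Y_i,\cj)$ for some $H \times T_i$-stable filtration $\cj$, with $t_{i+1}=\tau$. The zero locus of $\cj_1$ meets $Y_i^\circ$ in $O_{i+1} \times \Gm^i$.
\end{prop}

\begin{rmk}
The two maps $\lambda(\tau)s$ and $s$ in the proof below compare a trajectory before and after it passes a fixed point. This idea appears in the spaces of broken orbits of Thaddeus \cite{Th} and in the interpolating family of Drinfeld and Gaitsgory \cite{DG}.
\end{rmk}

\begin{proof}
The variety $X$ is a $0$-model, with $g$ and $\phi$ the identity. Assume that $Y_i$ has been constructed, and let $Y', g, \phi, \eta$ be as in \ref{model} (b). Choose a contracting slice $(\lambda,S)$ at a point $x \in O_{i+1}$. Let $\ci_n$ be the ideals on $U_i$ given by Lemma \ref{descent}, and set $\cj_n=\ci_n^\sharp$.

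Since $U_i=U_{i+1} \cup HS$, the schemes $$Y'_1=\phi^{-1}(U_{i+1}), \qquad Y'_2=Y' \times_{U_i} (H \times S)$$ form a smooth cover of $Y_i$. By Lemma \ref{sharp}, $\cj_n$ pulls back to the unit ideal on $Y'_1$. On $Y'_2$, it pulls back to the inverse image of $\fm_n$ under the smooth projection $Y'_2 \to S$. Therefore $\cj$ is a filtration.

Set $Y_{i+1}=\Bl(Y_i,\cj)$ and $t_{i+1}=\tau$. The group $H \times T_{i+1}$ acts on $Y_{i+1}$, and \ref{model} (a) follows from \ref{rees} (b). By \ref{rees} (a) and (c), $Y_{i+1}$ has a smooth cover by $Y''_1=Y'_1 \times \Gm$ and the fibre product $$Y''_2=\{(y,h,s,\tau) \in Y' \times H \times (S-\{x\}) \times \A^1;\ \phi(y)=h \lambda(\tau)s\}.$$ We check \ref{model} (b) on these two pieces.

On $Y''_1$, we keep the maps $\phi$ and $\eta$.

On $Y''_2$, we set $$\phi'(y,h,s,\tau)=hs, \qquad \eta'(y,h,s,\tau)=\eta(y) h \lambda(\tau) h^{-1},$$ where $\eta'$ is defined on the locus $t_1 \cdots t_{i+1} \neq 0$. By \ref{slice} (b), $\phi'$ takes values in $U_{i+1}$. Where $\eta'$ is defined, $$\eta' \cdot \phi'=\eta(y) \cdot \phi(y)=\pi g(y).$$ The map $$Y''_2 \to H \times (S-\{x\}) \times \A^{i+1}, \qquad (y,h,s,\tau) \mapsto (h,s,tg(y),\tau)$$ is a base change of $(\phi,tg)$, so it is smooth. Composing with the smooth map $a \times \mathrm{id}$, we see that $Y''_2 \to U_{i+1} \times \A^{i+1}$ is smooth.

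This proves \ref{model} (b). It also shows that $Y_{i+1}$ is reduced.
\end{proof}

\begin{cor}\label{last}
Assume that $X-Z$ is smooth. Then

(1) $t: Y_m \to \A^m$ is smooth.

(2) Let $V$ be an $H$-stable closed subvariety of $X$ with $V-Z$ smooth. Then the closure $V^\sharp$ of $(V-Z) \times \Gm^m$ in $Y_m$ is smooth over $\A^m$.

(3) Let $Z'$ be an $H$-stable closed subset of $Z$. Then its inverse image in $Y_m$ is the union of the divisors $t_j=0$ with $O_j \subset Z'$.
\end{cor}

\begin{proof}
Part (1) follows from \ref{model} (b), as $U_m=X-Z$. By Lemma \ref{sharp}, $g^{-1}(V^\sharp)=\phi^{-1}(V-Z)$ as schemes. The right side is smooth over $(V-Z) \times \A^m$. This gives (2).

Let $y \in Y_m-Y_m^\circ$ and let $j$ be the smallest index with $t_j(y)=0$. The image of $y$ in $Y_{j-1}$ lies in $Y_{j-1}^\circ$. By \ref{rees} (b) and Proposition \ref{tower}, $\pi(y) \in O_j$. By (1), such points are dense in the divisor $t_j=0$, so this divisor maps into $\overline{O_j}$. Since $\pi(Y_m^\circ)=X-Z$, part (3) follows.
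\end{proof}

\section{A resolution of Schubert varieties}

\subsection{}\label{stacks} We keep the assumptions of \ref{model} and assume that $X-Z$ is smooth. Set $T=T_m$ and $\cy=[Y_m/T]$.

The stack $\cy$ is obtained from $X$ by a sequence of weighted blow-ups. So it has finite diagonal, and its stabilizers are finite subgroup schemes of $T$. By Corollary \ref{last} (1), it is smooth and the equations $t_j=0$ define an ordered family of smooth divisors with simple normal crossings. The complement of their union is $X-Z$.

A morphism of stacks $f: \cu \to \ca$ is called \emph{stabilizer preserving} if the map of inertia stacks $I_{\cu} \to f^* I_{\ca}$ is an isomorphism. We recall three facts.

(a) (Bergh \cite[Theorem 1.2]{Be}.) Let $\ca$ be a smooth stack of finite type over $\kk$ with finite inertia and diagonalizable stabilizers, equipped with an ordered family of smooth divisors with simple normal crossings. Then there is a sequence $\ca' \to \ca$ of blow-ups with smooth centres and root constructions along divisors of the family, with the following properties. The coarse space of $\ca'$ is smooth. The transforms of the given divisors and the exceptional divisors map onto a simple normal crossings divisor in it. The sequence commutes with pullback along smooth stabilizer preserving morphisms, up to omitting the steps with empty centre.

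(b) An \'etale stabilizer preserving morphism of stacks with finite inertia induces an \'etale morphism of coarse spaces. See \cite{Ry}.

(c) A weighted blow-up of a stack with finite inertia and diagonalizable stabilizers induces a projective morphism of coarse spaces. Indeed, the new coarse space is the Proj of the direct image of $\bigoplus_{n \ge 0} \cj_n$ on the old one. Ordinary blow-ups and root constructions are special cases.

To follow a subvariety through the sequence in (a), we need a local model.

\begin{lem}\label{toric}
Let $V$ be as in Corollary \ref{last} (2) and $y \in V^\sharp$. Let $\Delta \subset T$ be the scheme-theoretic stabilizer of $y$ and $d=\dim X$. There are an open neighbourhood $\cu$ of $y$ in $\cy$, a diagonal action of $\Delta$ on $\A^d$ and an \'etale stabilizer preserving morphism $$f: \cu \to \ca=[\A^d/\Delta]$$ such that on $\cu$, each nonempty divisor $t_j=0$ is the pullback of a coordinate hyperplane and $[V^\sharp/T]$ is the pullback of a coordinate subspace.
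\end{lem}

\begin{proof}
By Sumihiro's theorem \cite{Su}, $y$ has a $T$-stable affine open neighbourhood $N$ in $Y_m$. All $T$-orbits have dimension $m$, so $Ty \cong T/\Delta$ is closed in $N$. The ideals of $Ty$ and of $V^\sharp$ in $\kk[N]$ are spanned by $T$-eigenfunctions.

Take the functions $t_j$ which vanish at $y$, together with eigenfunctions in the ideal of $V^\sharp$ whose differentials form a basis of its conormal space at $y$. Their differentials are independent, since $V^\sharp$ is smooth over $\A^m$. Complete them to eigenfunctions $f_1,\ldots,f_d$ in the ideal of $Ty$ whose differentials form a basis of the conormal space of $Ty$ at $y$. Lift a basis of the characters of $T/\Delta \cong Ty$ to eigenfunctions $u_1,\ldots,u_m$ on $N$.

After replacing $N$ by a smaller $T$-stable neighbourhood, we get an equivariant \'etale morphism $$(f_1,\ldots,f_d,u_1,\ldots,u_m): N \to \A^d \times T/\Delta$$ for which the divisors and $V^\sharp$ are pulled back as required. Dividing by $T$ gives a representable \'etale morphism $f: \cu=[N/T] \to \ca$.

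The map $I_{\cu} \to f^* I_{\ca}$ is a base change of the diagonal of $f$, hence an open immersion. It is an isomorphism over $y$. Since $f^* I_{\ca}$ is finite over $\cu$, the complement of $I_{\cu}$ has closed image in $\cu$. We remove this image from $\cu$.
\end{proof}

We come to the main theorem.

\begin{thm}\label{main}
Let $X$ be an irreducible $H$-variety and $Z \neq X$ be a closed subset with $X-Z$ smooth. Assume that $Z$ is a finite union of orbits, each of which contains a point with a contracting slice. Then there are a smooth irreducible $H$-variety $Y$ and an $H$-equivariant projective morphism $\pi: Y \to X$ such that

(1) $\pi$ is an isomorphism over $X-Z$, and $E=\pi^{-1}(Z)$ is a simple normal crossings divisor.

(2) For every $H$-stable closed subvariety $V$ of $X$ with $V-Z$ smooth, the closure $\tilde V$ of $\pi^{-1}(V-Z)$ is smooth and has normal crossings with $E$.

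(3) For every $H$-stable closed subset $Z'$ of $Z$, $\pi^{-1}(Z')$ is a union of irreducible components of $E$.
\end{thm}

\begin{proof}
Let $\cy' \to \cy$ be the sequence given by \ref{stacks} (a) and $Y$ be the coarse space of $\cy'$. Then $Y$ is smooth and irreducible. It is projective over $X$ by \ref{stacks} (c).

The action and the projection $H \times \cy \to \cy$ are smooth, surjective and stabilizer preserving. They pull back each divisor $t_j=0$ to the same divisor. So they pull back the sequence $\cy' \to \cy$ to the same sequence. Hence all centres are $H$-stable, and the action lifts to $\cy'$ and to $Y$.

The open substack $X-Z$ of $\cy$ is a smooth variety which meets none of the divisors. Its map to $\Spec \kk$ is smooth and stabilizer preserving, so the sequence is trivial over $X-Z$. Thus all exceptional divisors lie over $Z$, and $\pi^{-1}(Z)$ is the divisor in \ref{stacks} (a). This proves (1).

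By Corollary \ref{last} (3), the inverse image of $Z'$ in $\cy$ is the support of a Cartier divisor. The same then holds in $\cy'$. This proves (3).

For (2), we work over an open substack $\cu$ as in Lemma \ref{toric}. Let $L \subset \ca$ be the coordinate subspace in that lemma. Let $\ca' \to \ca$ be the sequence in \ref{stacks} (a) for the coordinate hyperplanes in that lemma, and let $A'$ be the coarse space of $\ca'$. By functoriality, $$\cy' \times_{\cy} \cu=\ca' \times_{\ca} \cu.$$ By \ref{stacks} (b), we get an \'etale morphism $\bar f$ from the corresponding open subset of $Y$ to $A'$.

The torus $\Gm^d$ acts on $\ca$ and preserves the coordinate hyperplanes. As above, this action lifts to $\ca'$ and to $A'$. It has a dense orbit on $A'$, so $A'$ is a smooth toric variety. The divisor $D \subset A'$ given by \ref{stacks} (a) is a union of toric divisors, and $E=\bar f^{-1}(D)$ on our open subset.

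The part of $\ca'$ over $A'-D$ is an open substack of $\ca$. Intersect it with $L$, and let $L'$ be the closure of the image in $A'$. Then $L'$ is irreducible and torus-stable, so it is an orbit closure. Since $\bar f$ is open, $\tilde V=\bar f^{-1}(L')$ on our open subset. In a smooth toric variety, an orbit closure has normal crossings with any union of toric divisors. This proves (2).
\end{proof}

\subsection{}\label{flag} Let $V$ be a proper closed subvariety of a smooth irreducible variety $X$. By a \emph{strong embedded resolution} of $V$ we mean a projective birational morphism $\pi: Y \to X$ with $Y$ smooth such that

(a) $\pi$ is an isomorphism over $X-\Sing V$;

(b) $E=\pi^{-1}(\Sing V)$ is a simple normal crossings divisor;

(c) the strict transform of $V$ is smooth and has normal crossings with $E$.

Let $G$ be a connected reductive group over $\kk$. Let $B$ and $B^-$ be opposite Borel subgroups, $W$ be the Weyl group of $B \cap B^-$ and $P \supset B$ be a (reduced) parabolic subgroup.

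\begin{cor}\label{schubert}
(1) Every union $V \neq G/P$ of Schubert varieties in $G/P$ has a $B$-equivariant strong embedded resolution.

(2) There is a $B$-equivariant birational morphism from a smooth projective variety to $G/P$, which is an isomorphism over the open cell, such that the inverse image of every union $V \neq G/P$ of Schubert varieties is a simple normal crossings divisor.
\end{cor}

\begin{rmk}
The Bott--Samelson variety of the longest element does not have property (2). Already for $SL_3$, its fibre over the base point is a curve in a threefold.
\end{rmk}

\begin{proof}
Every $B$-orbit contains a point $x=\dot w P$ with $w \in W$. Let $S=B^- x$ be the opposite cell. It is an affine space and meets $Bx$ only at $x$. Let $\lambda$ be a cocharacter of $B \cap B^-$ which is negative on all the roots of $B$. Then \ref{slice} (a) and (c) hold. Since $\Lie(B)+\Lie(B^-)=\Lie(G)$, the differential of $B \times S \to G/P$ is surjective at every point $(1,s)$, and hence everywhere. So $(\lambda,S)$ is a contracting slice for $H=B$.

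Now apply Theorem \ref{main}. For (1), take $Z=\Sing V$. For (2), take for $Z$ the complement of the open cell.
\end{proof}

The equivariance allows us to transfer the result to two related families.

\begin{cor}
Assume that $\kk$ is an algebraic closure of a finite field and that $F: G \to G$ is a Frobenius map with $F(B)=B$. Let $w \in W$ be different from the longest element. Then the closed Deligne--Lusztig variety \cite{DL} $$\overline{X(w)}=\{gB \in G/B;\ g^{-1}F(g) \in \overline{B \dot w B}\}$$ has a $G^F$-equivariant strong embedded resolution in $G/B$.
\end{cor}

\begin{proof}
Let $\pi: Y \to G/B$ be the resolution of $V=\overline{B \dot w B}/B$ in Corollary \ref{schubert} (1). The Lang map is \'etale, so the map $\ell: G \to G/B$ given by $\ell(g)=g^{-1}F(g)B$ is smooth. It satisfies $\ell(\gamma g b)=b^{-1}\ell(g)$ for $\gamma \in G^F$ and $b \in B$. Set $$Y_F=\{(g,y) \in G \times Y;\ \ell(g)=\pi(y)\}/B,$$ where $(g,y) \cdot b=(gb,b^{-1}y)$. This is a closed $G^F$-stable subscheme of $G \times^B Y$. The latter is projective, because $Y$ has a $B$-linearized ample line bundle \cite{Su}.

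Consider the map $Y_F \to G/B$ induced by $(g,y) \mapsto gB$. Its pullback along the quotient map $G \to G/B$ is the pullback of $\pi$ along $\ell$. The inverse image of $\overline{X(w)}$ in $G$ is $\ell^{-1}(V)$, and that of its singular locus is $\ell^{-1}(\Sing V)$. So \ref{flag} (a), (b) and (c) hold after pullback to $G$. The strict transform of $V$ and the components of $E$ are $B$-stable, so these properties descend to $Y_F$.
\end{proof}

\begin{cor}
Let $V_1$ be a Schubert variety and $V_2$ be an opposite Schubert variety in $X=G/P$. Then the Richardson variety $R=V_1 \cap V_2$ has a projective resolution which is an isomorphism over the smooth locus, and for which the inverse image of $\Sing R$ is a simple normal crossings divisor.
\end{cor}

\begin{proof}
Let $\tilde V_1 \to V_1$ and $\tilde V_2 \to V_2$ be the strict transforms given by Corollary \ref{schubert} (1) for $B$ and $B^-$. If $V_i=X$, we take the identity map. The map $$B \times B^- \times X \to X \times X, \qquad (b,b',x) \mapsto (bx,b'x)$$ is smooth, again because $\Lie(B)+\Lie(B^-)=\Lie(G)$. By base change, the maps $$B \times B^- \times R \to V_1 \times V_2, \qquad B \times B^- \times (\tilde V_1 \times_X \tilde V_2) \to \tilde V_1 \times \tilde V_2$$ are smooth. The first shows that $\Sing R=R \cap (\Sing V_1 \cup \Sing V_2)$. The second then shows that $\tilde V_1 \times_X \tilde V_2 \to R$ has the required properties.
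\end{proof}

\section{Other orbit closures}

For linear actions, a slice can be read off from the normal space.

\begin{lem}\label{linear}
Let $X$ be a representation of $H$, $x \in X$ and $\lambda$ be a cocharacter of $H_x$ satisfying \ref{slice} (c). Assume that the tangent space of $Hx$ at $x$ is $\Lie(H)x$ and that all weights of $\lambda$ on $X/\Lie(H)x$ are positive. Then there is a contracting slice at $x$.
\end{lem}

\begin{proof}
Let $N$ be a $\lambda$-stable complement to $\Lie(H)x$ and $S=x+N$. Then \ref{slice} (a) holds. The smooth locus of $a$ has the form $H \times S'$, where $S'$ is a $\lambda$-stable open subset of $S$ containing $x$. Hence $S'=S$. As $a$ is smooth, $S \cap Hx$ has codimension $\dim N$ in $S$. So it is finite. It is also $\lambda$-stable, hence equal to $\{x\}$.
\end{proof}

\begin{cor}
In each of the following cases, $V$ has an equivariant strong embedded resolution in $X$.

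(1) $X$ is the space of representations of a Dynkin quiver with a given dimension vector, over a field $\kk$ of any characteristic, and $V \neq X$ is a union of orbit closures.

(2) $X=\fg$ is the Lie algebra of a simple algebraic group $G$, the characteristic is zero or very good for $G$, and $V$ is a union of nilpotent orbit closures.
\end{cor}

\begin{proof}
In both cases $V$ contains only finitely many orbits. By Theorem \ref{main} with $Z=\Sing V$, it is enough to check the assumptions of Lemma \ref{linear} at each point of $V$.

(1) Let $H$ be the group of base changes and let $x$ correspond to a representation $M$. We use the following standard facts, see \cite{Ri}. The stabilizer of $x$ is the smooth group of automorphisms of $M$, and $X/\Lie(H)x=\Ext^1(M,M)$. The indecomposable representations $M_1, M_2, \ldots$ can be numbered so that $$\Hom(M_i,M_j)=0 \text{ for } i>j, \qquad \Ext^1(M_i,M_j)=0 \text{ for } i \le j.$$

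Write $M=\bigoplus M_i^{n_i}$ and let $\lambda(t)$ act on $M_i^{n_i}$ by $t^{-i}$. Then $\lambda$ has weight $i-j$ on linear maps from $M_i^{n_i}$ to $M_j^{n_j}$. So its weights on $\Ext^1(M,M)$ are positive. An automorphism $h$ of $M$ is block triangular, and $\lambda(t)^{-1} h \lambda(t)$ tends to its block diagonal part as $t \to 0$.

(2) Let $H=G \times \Gm$, where $\Gm$ acts by scalars. Let $e \in \fg$ be nilpotent. By \cite[sections 2 and 5]{Ja}, the tangent space of $Ge$ at $e$ is $[\fg,e]$, and there is a cocharacter $\gamma$ of $G$, with weight spaces $\fg(j)$, such that

(a) $e \in \fg(2)$ and $\fg(j) \subset [\fg,e]$ for $j \ge 2$;

(b) $\lim_{t \to 0} \gamma(t) g \gamma(t)^{-1}$ exists for all $g \in G_e$.

By (a), $He=Ge$. Set $\lambda(t)=(\gamma(t)^{-1},t^2)$. Then $\lambda$ fixes $e$ and has weight $2-j$ on $\fg(j)$. By (a), its weights on $\fg/[\fg,e]$ are positive. Every element of $H_e$ lies in $\lambda(\Gm)(G_e \times 1)$, so \ref{slice} (c) follows from (b).
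\end{proof}

\end{document}
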